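\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cT}{\mathcal{T}}

\begin{document}

\title[Compactifications of hyperbolic groups]{Hyperbolic groups admit
differentiable compactifications, in a dimension linear in the regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A convex cocompact Kleinian group acts conformally on a closed ball.
Farrell and Lafont showed that every torsion-free hyperbolic group has a
topological action of the same kind, and asked which ones have a
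differentiable action. We prove that each of them has, for every finite
$r$, a uniformly quasiconformal $C^r$ action of this kind on a ball of
dimension $O(r)$. This order of growth is optimal: if $r$ exceeds the
dimension by $2$ or more, such an action exists only when the group is
virtually Kleinian.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma$ be a non-elementary torsion-free hyperbolic group and $Z$
its Gromov boundary.

When $\Gamma$ is a uniform lattice of a rank one symmetric space, it acts
analytically on the closed ball obtained by adding $Z$ to that space, and
it preserves a classical geometry at infinity. Kloeckner \cite{Kl} looked
for further geometries of this type among symmetric spaces of higher rank.
He found that, apart from Euclidean spaces, their Hadamard
compactifications carry no invariant $C^1$ structure.

One may instead keep negative curvature and give up symmetry. We show
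that differentiable compactifications then always exist, provided the
ball is allowed to have a large dimension, and that their boundary
geometry can be taken quasiconformal. Within this class we determine the
cost of regularity: either $\Gamma$ comes virtually from conformal
geometry, or the least dimension of a $C^r$ compactification grows
linearly with $r$.

\subsection{Differentiable compactifications of a group}

We take Kleinian groups as a pattern.

\begin{definition}\label{def}
A \emph{$C^r$ compactification} of $\Gamma$ of dimension $N$ is an action
of $\Gamma$ by $C^r$ diffeomorphisms on the closed ball $D^N$, together
with an equivariant topological embedding $Z\subset\partial D^N$, such
that:
\begin{enumerate}
\item[(i)] the action on $D^N\setminus Z$ is properly discontinuous and
cocompact;
\item[(ii)] if $g_j\to\xi\in Z$ and $g_j^{-1}\to y\in Z$, then the maps
$g_j$ converge to $\xi$ locally uniformly on $D^N\setminus\{y\}$.
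\end{enumerate}
It is \emph{quasiconformal} if $\|Dg(x)\|\,\|Dg(x)^{-1}\|$ is bounded
independently of $g\in\Gamma$ and $x\in D^N$.
\end{definition}

The embedded copy of $Z$ is the limit set of the action. It need not fill
the sphere.

\subsection{Existence and rigidity}

We review three classes of groups, in order of increasing difficulty.

\subsubsection*{Kleinian groups}
Here a \emph{Kleinian group} is a convex cocompact group of isometries of
a real hyperbolic space of any dimension. The closed Poincar\'e ball is
an analytic and conformal compactification of such a group.

\subsubsection*{Negatively curved manifolds}
For a closed manifold with strictly quarter-pinched negative curvature,
the sphere at infinity has an invariant $C^1$ structure \cite{HP}. On the
other hand, $C^\infty$ horospherical foliations occur only in locally
symmetric spaces \cite{BFL,BCG}.

\subsubsection*{General hyperbolic groups}
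Farrell and Lafont \cite{FL} constructed for every $\Gamma$ an action on
a ball by homeomorphisms, properly discontinuous and cocompact away from
a limit set. They asked which hyperbolic groups admit a smooth version.
In view of \cite{BFL} they suggested that perhaps only lattices do. In
each finite class of differentiability, all of them do.

\begin{theorem}\label{existence}
There is a constant $C=C(\Gamma)$ such that, for every integer
$r\geqslant1$, the group $\Gamma$ admits a quasiconformal $C^r$
compactification of dimension at most $Cr$.
\end{theorem}

Rigidity appears once the regularity overtakes the dimension.

\begin{theorem}\label{rigidity}
If $\Gamma$ admits a quasiconformal $C^r$ compactification of dimension
$N$ with $r\geqslant N+2$, then $\Gamma$ is virtually Kleinian.
\end{theorem}

\begin{corollary}
If $\Gamma$ is not virtually Kleinian, the least dimension $N(\Gamma,r)$
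of a quasiconformal $C^r$ compactification satisfies
\[r-1\leqslant N(\Gamma,r)\leqslant Cr,\]
and $\Gamma$ has no quasiconformal $C^\infty$ compactification.
\end{corollary}

The corollary applies whenever $\Gamma$ has property (T) or is not linear.
We do not treat groups with torsion, and we leave open the existence of
$C^\infty$ compactifications that are not quasiconformal.

Several earlier ideas enter the proofs. We embed a snowflake of $Z$ in a
Euclidean space, as Assouad \cite{As} and Bonk and Schramm \cite{BS} did
without equivariance. The comparison of rates that gives differentiability
goes back to \cite{HP}. The use of a correspondence whose two projections
have contractible fibres is in the spirit of Dowker \cite{Do}. Theorem
\ref{rigidity} starts from Tukia's zooming argument \cite{Tu}; for related
results on quasiconformal Anosov flows see \cite{Yu,Sa}. The threshold
between our two theorems is of the same nature as the one between
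Whitney's function \cite{Wh}, nonconstant on a connected set of critical
points, and Morse's theorem on critical values \cite{Mo}.

\subsubsection*{Structure of the paper}
Section \ref{models} attaches to each $y\in Z$ a half-space with a copy of
$Z\setminus\{y\}$ in its boundary. The main difficulty is to identify the
complements of these copies with one fixed $\Gamma$-manifold, and we do
so for one model in Section \ref{one}. Theorem \ref{existence} follows in
Section \ref{proofA}. Section \ref{proofB}, which does not use this
construction, proves Theorem \ref{rigidity}.

\section{The boundary and its half-space models}\label{models}

\subsection{The boundary}

By \cite{NS}, $\Gamma$ has a left-invariant roughly geodesic metric $d$,
quasi-isometric to a word metric, with the following property. The Gromov
product $(\cdot|\cdot)$ based at $1$ extends continuously to
$\Gamma\cup Z$, and $\delta=e^{-(\cdot|\cdot)}$ satisfies the triangle
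inequality. The metric space $(Z,\delta)$ is Ahlfors regular of some
dimension $Q$ \cite{BHM}. Put $|g|=d(1,g)$ and
\[\beta_y(g)=2(g|y)-|g|,\qquad
\delta_y(\xi,\eta)=\frac{\delta(\xi,\eta)}{\delta(\xi,y)\delta(\eta,y)}.\]
Then $\beta_y(gh)=\beta_y(g)+\beta_{g^{-1}y}(h)$ and
\begin{equation}\label{conformal}
\begin{aligned}
\delta(g^{-1}\xi,g^{-1}\eta)
 &=e^{(\beta_\xi(g)+\beta_\eta(g))/2}\,\delta(\xi,\eta),\\
\delta_{g^{-1}y}(g^{-1}\xi,g^{-1}\eta)
 &=e^{-\beta_y(g)}\,\delta_y(\xi,\eta).
\end{aligned}
\end{equation}

Let $Z^{(2)}$ be the space of pairs of distinct points, with the maximum
metric. We say that $g$ is \emph{near} $(\xi,y)$ if $g^{-1}(\xi,y)$ lies
in a given large compact subset of $Z^{(2)}$, on which constants may
depend. These elements form a bounded neighbourhood of a geodesic from
$\xi$ to $y$, roughly parametrized by $\beta_y$. In particular, boundedly
many of them have $\beta_y(g)$ in a given unit interval, and they satisfy
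\begin{equation}\label{tree}
(g|y)=\max\{(\xi|y),\beta_y(g)\}+O(1).
\end{equation}

We use a few more standard facts. The action on distinct triples of $Z$
is cocompact. If the stabilizer of $y$ is nontrivial, it is cyclic,
$\beta_y$ is injective on it, and it fixes a second point $y^-$. The orbit
of $(y^-,y)$ is then closed and discrete in $Z^{(2)}$.

\subsection{Poincar\'e series}

Let $0<\eps\leqslant1/4$ and let $\psi$ be a compactly supported Lipschitz
function on $Z^{(2)}$. For $\xi,\eta\neq y$ set
\[D_y(\xi,\eta)=\sum_{g\in\Gamma}e^{\eps\beta_y(g)}
\big(\psi(g^{-1}\xi,g^{-1}y)-\psi(g^{-1}\eta,g^{-1}y)\big).\]
Only elements near $(\xi,y)$ or $(\eta,y)$ contribute. By
\eqref{conformal}, a term with $\beta_y(g)=t$ is bounded by
\begin{equation}\label{term}
Ce^{\eps t}\min\{1,e^{-t}\delta_y(\xi,\eta)\}.
\end{equation}
So the series converges and
$|D_y(\xi,\eta)|\leqslant C\delta_y(\xi,\eta)^\eps$. It is additive,
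$D_y(\xi,\eta)+D_y(\eta,\zeta)=D_y(\xi,\zeta)$, and equivariant:
\[D_y(g\xi,g\eta)=e^{\eps\beta_y(g)}D_{g^{-1}y}(\xi,\eta).\]

\begin{lemma}\label{holder}
The function $D$ is locally $\eps$-H\"older in $(\xi,\eta)$ and locally
$\frac14$-H\"older in $y$.
\end{lemma}

\begin{proof}
The first claim follows from additivity and the bound on $D$. Let $y,y'$
be at a small distance $\tau$ from each other and at a definite distance
from $\xi,\eta$. Put $e^T=\tau^{-1/2}$.

If $\min\{(g|y),(g|y')\}\leqslant T$, the triangle inequality for $\delta$
and \eqref{conformal} show that $|\beta_y(g)-\beta_{y'}(g)|$ and
$\delta(g^{-1}y,g^{-1}y')$ are $O(\tau e^T)$. These terms contribute
$O(\tau e^{(1+\eps)T})$ to $D_y-D_{y'}$. By \eqref{tree} and \eqref{term},
the other terms contribute $O(e^{(\eps-1)T})$ to each series. Both bounds
are $O(\tau^{(1-\eps)/2})$.
\end{proof}

\begin{lemma}\label{separate}
There are functions $\psi_1,\dots,\psi_n$, with $n\leqslant3Q/\eps+1$,
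whose series have no common zero among distinct triples $(\xi,\eta,y)$.
\end{lemma}

\begin{proof}
We first fix a triple and look for one $\psi$ with $D_y(\xi,\eta)\neq0$.

Suppose that $y$ has a nontrivial stabilizer. We may assume
$\xi\neq y^-$. When $\beta_y(g)$ is large, $g^{-1}(\xi,y)$ and
$g^{-1}(\eta,y)$ are close to the orbit of $(y^-,y)$, so they avoid a
fixed neighbourhood of $(\xi,y)$. Let $\psi$ run through bump functions of
height $1$ shrinking to $(\xi,y)$. By dominated convergence,
$D_y(\xi,\eta)$ tends to $1-e^{\eps\beta_y(g)}$ if some $g$ maps $(\xi,y)$
to $(\eta,y)$, and to $1$ otherwise. Neither limit is zero.

Suppose now that the stabilizer is trivial. Fix a large $L$, and let
$\Pi\subset Z^{(2)}$ be the closed discrete set of pairs fixed by a
conjugate of some $g\neq1$ with $|g|\leqslant L$. Let $g_j\to y$ be a
sequence near $(\xi,y)$ with bounded steps.

The sequence $g_j^{-1}(\xi,y)$ has an accumulation point $\pi\notin\Pi$.
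Otherwise it would be asymptotic to a sequence $\pi_j\in\Pi$, and
$g_j\pi_j$ would eventually be a constant $(\xi',y')$, by discreteness.
Now $g_j^{-1}$ brings every point other than $y$ close to $g_j^{-1}\xi$.
This would force $y'=y$, contrary to our assumption.

Replacing the triple by its image under a suitable $g_j^{-1}$, we may take
$(\xi,y)$ and $(\eta,y)$ as close to $\pi$ as we wish. Put
$\tau=\delta(\xi,\eta)$ and
$\psi=(\tau-\operatorname{dist}(\cdot,(\xi,y)))_+$. The term $g=1$ equals
$\tau$, and the other terms with $|g|\leqslant L$ vanish. By \eqref{tree},
each remaining nonzero term has $|t|\geqslant L-O(1)$, where
$t=\beta_y(g)$, and it is bounded by $C\tau e^{\eps t}\min\{1,e^{-t}\}$.
Their sum is at most $Ce^{-\eps L}\tau$, with $C$ independent of $L$.
Hence $D_y(\xi,\eta)\neq0$ if $L$ is large.

By cocompactness on triples, finitely many functions suffice for all
triples. We get a nowhere vanishing map $D$ to some $\R^n$. By Lemma
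\ref{holder}, the lines spanned by its values form a set of Hausdorff
dimension at most $3Q/\eps$. As long as $n-1>3Q/\eps$, we project along a
line outside this set, which replaces the $\psi_i$ by $n-1$ linear
combinations.
\end{proof}

\subsection{Models}

A \emph{model} of dimension $N$ is a list of exponents
$\eps_i\in(0,1/4]$ and functions $\psi_i$, $1\leqslant i\leqslant N$, with
$\psi_N=0$, whose series have no common zero among distinct triples. From
now on $D$ denotes the vector of these series. With the quasi-norm
$\|x\|=\max|x_i|^{1/\eps_i}$, cocompactness on triples gives
$\|D_y(\xi,\eta)\|\asymp\delta_y(\xi,\eta)$.

Fix $\xi_1\neq\xi_2$ in $Z$ and a Lipschitz partition of unity
$(\chi_1,\chi_2)$ with $\chi_j=0$ near $\xi_j$. Define
\[f_y(\xi)=\chi_1(y)D_y(\xi,\xi_1)+\chi_2(y)D_y(\xi,\xi_2).\]
Then $f_y(\xi)-f_y(\eta)=D_y(\xi,\eta)$ and
$\max\{1,\|f_y(\xi)\|\}\asymp e^{(\xi|y)}$. Thus $f_y$ embeds
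$Z\setminus\{y\}$ as a closed subset $\Lambda_y$ of the boundary of
$\R^N_+=\R^{N-1}\times[0,\infty)$.

There is a unique affine map $A_y(g)$ with linear part
$\operatorname{diag}(e^{\eps_i\beta_y(g)})$ such that
$f_y(g\xi)=A_y(g)f_{g^{-1}y}(\xi)$. Its translation part is
$\sum_j\chi_j(g^{-1}y)f_y(g\xi_j)$, so $A_y(g)$ is $\frac14$-H\"older in
$y$. By uniqueness, the formula
\[g\cdot(y,x)=(gy,A_{gy}(g)x)\]
defines an action of $\Gamma$ on $Z\times\R^N_+$. It preserves the open set
\[\cW=\{(y,x):x\notin\Lambda_y\}.\]

Given $g$ and $y$, choose $\eta$ such that $g$ is near $(\eta,y)$. Then
$f_{g^{-1}y}(g^{-1}\eta)$ is bounded, whence
\begin{equation}\label{shadow}
\|A_y(g)0-f_y(\eta)\|\leqslant Ce^{\beta_y(g)}.
\end{equation}
Together with \eqref{tree}, this gives
\begin{equation}\label{size}
\max\{1,\|A_y(g)0\|,e^{\beta_y(g)}\}\asymp e^{(g|y)}.
\end{equation}

\begin{lemma}\label{proper}
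The action on $\cW$ is proper and cocompact.
\end{lemma}

\begin{proof}
The map $A_y(g)$ multiplies the quasi-distance to the limit set by
$e^{\beta_y(g)}$. If $g$ takes a point of a given compact subset of $\cW$
to a point $(y,x)$ of the same set, then $\beta_y(g)$ and $A_y(g)0$ are
bounded. By \eqref{size}, $|g|$ is bounded too.

Given $(y,x)\in\cW$, let $f_y(\xi)$ be a nearest point of $\Lambda_y$, at
quasi-distance $e^t$. Take $g$ near $(\xi,y)$ with $\beta_y(g)=t+O(1)$.
Then $g^{-1}\cdot(y,x)$ lies in a fixed compact subset of $\cW$.
\end{proof}

\subsection{Families}

Let $X$ be a manifold. A map defined on an open subset of $Z\times X$ is
\emph{fibrewise smooth} if all its derivatives along $X$ exist and are
jointly continuous. A \emph{family} is a subset of $Z\times X$ invariant
under a fibrewise smooth action of $\Gamma$ that covers the action on $Z$.
An \emph{isomorphism} of families is an equivariant homeomorphism over $Z$
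that is fibrewise smooth, as is its inverse. A family is \emph{trivial} if
it is isomorphic to $Z\times V$ with the diagonal action, where $V$ is a
smooth $\Gamma$-manifold with boundary.

We need a version of Ehresmann's theorem.

\begin{lemma}\label{ehresmann}
Let $\cY_s\subset Z\times X$, $s\in[0,1]$, be families for actions that
depend smoothly on $s$. Assume that $\Gamma$ acts properly and cocompactly
on $\cY=\bigcup\{s\}\times\cY_s$. Assume that $\cY$ is locally defined by
conditions $E=0$ and $G\leqslant1$ that are fibrewise smooth, $s$ being
counted as a fibre variable. Assume finally that for fixed $(s,y)$ the map
$E$ is a submersion and $1$ is a regular value of $G$ on $\{E=0\}$. Then
$\cY_0$ and $\cY_1$ are isomorphic.
\end{lemma}

\begin{proof}
Locally, $\partial/\partial s$ lifts to a fibrewise smooth vector field
that preserves $y$ and is tangent to $\cY$ and to its boundary. An
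equivariant partition of unity gives an invariant lift. By cocompactness
its flow is defined for all $s\in[0,1]$, and it provides the isomorphism.
\end{proof}

\section{Study of one model}\label{one}

In this section $\eps=1/4$, and $\psi_1,\dots,\psi_n$ are given by Lemma
\ref{separate}.

\begin{proposition}\label{trivial}
For every large $k$, the model of dimension $n+k+1$ with all exponents
equal to $\eps$ and with functions $\psi_1,\dots,\psi_n,0,\dots,0$ has a
trivial family $\cW$.
\end{proposition}

We shall read a point $v$ of a large sphere as a mass distribution on
$\Gamma$. Consider the pairs $(x,v)$ such that $v$ is concentrated and $x$
is a point of hyperbolic space close to its centre. For fixed $x$ the
admissible $v$ form a disc, and this identifies the set of pairs with
$\cW$. For fixed $v$ the admissible $x$ form a disc, and this shows that
the set of pairs does not depend on $y$.

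\subsection{A neighbourhood of the convex hull}

Let $H=\R^n\times(0,\infty)$, with its hyperbolic metric $d_H$. The model
with $k=0$ gives an action on $Z\times H$ that is isometric on fibres. Put
$p_g=A_y(g)(0,1)$. Since
\[d_H\big((0,1),(z,h)\big)=2\log\max\{1,|z|,h\}-\log h+O(1),\]
equivariance and \eqref{size} give
\begin{equation}\label{rough}
d_H(p_g,p_{g'})=\eps\,d(g,g')+O(1).
\end{equation}
By the Morse lemma, the closed convex hull $C_y$ of the points $p_g$ lies
within a uniformly bounded distance of them. These points accumulate at
$\infty$ and, by \eqref{shadow}, on all of $\Lambda_y$. So $C_y$ contains
the upward ray from each of its points, and the vertical lines above
$\Lambda_y$.

\begin{lemma}\label{G0}
There is an invariant fibrewise smooth function $G_0\geqslant0$ on
$Z\times H$ with the following properties. It vanishes where
$d_H(x,C_y)\leqslant1$, and it tends uniformly to infinity with
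$d_H(x,C_y)$. Where it is positive, its derivative is negative in the
upward direction and in the direction of any point of $C_y$.
\end{lemma}

\begin{proof}
For large $\sigma$, the function
$\rho=-\log\sum_g(\cosh d_H(x,p_g))^{-\sigma}$ is fibrewise smooth, and it
is large exactly when $d_H(x,C_y)$ is large. The vector $-\nabla\rho$ is a
positive combination of directions pointing to $C_y$. From far away,
$C_y\cup\{\infty\}$ is seen under an angle less than $\pi/2$. Take
$G_0=\chi(\rho)$, where $\chi$ vanishes up to a large constant, has
positive derivative afterwards and tends to infinity.
\end{proof}

\begin{lemma}\label{disc}
The family $\cW$ of Proposition \ref{trivial} is isomorphic to
\[\cD=\{(y,x,q)\in Z\times H\times\R^k:G_0(y,x)+|q|^2\leqslant1\},\]
where $\Gamma$ acts trivially on $\R^k$.
\end{lemma}

\begin{proof}
Write $x=(z,h)$ and $\zeta=(z,hq)$. In the coordinates $(\zeta,h)$ the
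action is that of the model. For fixed $\zeta$, the function $G_0+|q|^2$
has negative derivative in $h$ wherever it is positive, and it tends to
$0$ as $h\to\infty$. It vanishes identically if $\zeta\in\Lambda_y$.
Otherwise it tends to infinity as $h\to0$, by \eqref{shadow}.

Thus $\cD=\{h>0,\ h\geqslant\tau(y,\zeta)\}$, where $\tau$ is continuous,
vanishes exactly on $\Lambda_y$ and is fibrewise smooth elsewhere. Let
$\kappa\colon[0,1]\to[0,1]$ be smooth, nondecreasing, zero near $0$ and
such that $\kappa(1)=1$. The map
$(\zeta,h)\mapsto(\zeta,h-\tau\kappa(\tau/h))$ is an isomorphism onto $\cW$.
\end{proof}

On $\{G_0<2\}$ we also fix a probability vector
$\lambda(y,x)=(\lambda_g)_{g\in\Gamma}$, by normalizing a wide bump
function of $d_H(x,p_g)$. It is equivariant and fibrewise smooth, and
$d_H(x,p_g)$ is bounded when $\lambda_g>0$.

\subsection{Mass distributions}

Fix a smooth nonincreasing function $w$ on $[0,\infty)$, equal to $1-t^2$
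on $[0,1/2]$ and to $0$ on $[1,\infty)$. Let $a>0$ be small, depending
only on $w$, and put $a_j=(1+j/100)a$. Next take $R$ large, and then
$\alpha>0$ small in terms of $R$. We write $o(1)$ for quantities that these
last two choices make uniformly small. The function
\[\omega(t)=\tfrac14\big(t+\sqrt{t^2+\alpha^2}\big)^2\]
satisfies $\omega'(t)>0$ and $\omega'(t)\geqslant2t$. On $[-1,1]$ we have
$t_+^2\leqslant\omega(t)\leqslant t_+^2+O(\alpha)$ and
$t\omega'(t)=2\omega(t)+O(\alpha)$.

Given real numbers $(v_g)_{g\in\Gamma}$ with $\sum v_g^2\leqslant1$, define
for $x\in H$ and $m\in\Gamma$
\begin{align*}
U(x)&=1-\sum_gw\big(d_H(x,p_g)/R\big)\,\omega(v_g),\\
u_m&=1-\sum_gw\big(\eps\,d(m,g)/R\big)\,\omega(v_g).
\end{align*}
The numbers $u_m$ do not depend on $y$. Place the mass $\omega(v_g)$ at
$p_g$. A union of two balls of radius $2R$ has mass at most $1+o(1)$.
Hence $U$ is $o(1)$-Lipschitz, and $u_m=U(p_m)+o(1)$ by \eqref{rough}.

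\begin{lemma}\label{convex}
The set $\{U\leqslant2a\}$ is convex, has diameter at most $R/4$, and the
Hessian of $U$ is at least $R^{-2}$ on it.

Suppose moreover that $G_0(y,x)<2$, that $U(x)\leqslant a_3$ and that
$u_{m'}\geqslant a$ for all $m'$. If $u_m\leqslant a_1$ and $\lambda_g>0$,
then $w(\eps\,d(m,g)/R)\geqslant1-a/2$.
\end{lemma}

\begin{proof}
Let $U(x)\leqslant2a$. Then $B(x,2R)\setminus B(x,R/8)$ has mass at most
$200a$, and $B(x,R/8)$ has mass at least $1-202a$. Two such inner balls
must meet, which bounds the diameter. On $B(x,R/4)$, the convexity of the
hyperbolic distance gives
\[R^2\operatorname{Hess}U\geqslant2(1-202a)-200a\sup|w''|\geqslant1.\]
This proves the first part.

For the second part, let $x'$ be the midpoint of $x$ and $p_m$. It lies at
bounded distance from $C_y$, hence from some $p_{m'}$. Therefore
\[a-o(1)\leqslant U(x')\leqslant a_3+o(1)-\frac{d_H(x,p_m)^2}{8R^2}.\]
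So $d_H(x,p_m)^2/R^2\leqslant a/4$, and the claim follows from
\eqref{rough}.
\end{proof}

Let $\theta_1,\theta_2$ be smooth functions that increase from $0$ to $1$,
with positive derivative, on $(a,a_1)$ and on $(a_2,a_3)$ respectively,
and that are locally constant elsewhere. Set
\[G_1=2\prod_m\theta_1(u_m),\qquad G_2=2\,\theta_2(U(x)),\qquad
G=G_0+G_1+G_2.\]
Where $G_1<2$, let $\mu$ be the probability vector proportional to
$(1-\theta_1(u_m))_m$. Neither $G_1$ nor $\mu$ depends on $y$ or $x$.

Let $x_0$ be the barycentre of the points $p_m$ with weights $\mu_m$,
computed in the hyperboloid model. Then $x_0\in C_y$, and
$U(x_0)\leqslant a_1+o(1)$ by Lemma \ref{convex}. Hence
\begin{equation}\label{centre}
G_0=G_2=0\quad\text{when }d_H(x,x_0)\leqslant1.
\end{equation}

Put $J(x)=\{g:d_H(x,p_g)\leqslant3R\}$. This set has diameter at most
$L=7R/\eps$. At a point where $G<2$, Lemma \ref{convex} shows that
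$\lambda$ and $\mu$ are supported in $J(x)$. Near such a point, $G$ and
$\mu$ involve only the $v_g$ with $g\in J(x)$.

\subsection{The correspondence}

We now realize the $v_g$ as functions on a manifold. Let $P$ be the Rips
complex of probability vectors on $\Gamma$ whose support has diameter at
most $L$. Let $B$ be the universal cover of an open subset of a Euclidean
space that is homotopy equivalent to a finite $K(\Gamma,1)$.

The action on $P$ is free, so there is an equivariant map
$\iota\colon P\to B$. By the Stone--Weierstrass theorem on $P/\Gamma$, we
may assume that $\iota$ is locally a smooth function of finitely many
coordinates.

The points $\iota(\nu)$ such that the support of $\nu$ comes within $L$ of
$1$ form a compact set. Choose smooth compactly supported functions
$\varphi_1,\dots,\varphi_k$ on $B$, each with support disjoint from its
nontrivial translates, such that $\sum\varphi_i^2\leqslant1$ with equality
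near this compact set. This is possible for every large $k$. The vectors
\[e_g(b)=\big(\varphi_1(g^{-1}b),\dots,\varphi_k(g^{-1}b),0\big)
\in\R^{k+1}\]
are pairwise orthogonal and have norm at most $1$. For $(b,v)\in B\times
S^k$ put $v_g=\langle v,e_g(b)\rangle$, and let $\Gamma$ act trivially on
$S^k$. The product defining $G_1$ is locally finite, so $G$ becomes an
invariant fibrewise smooth function on $Z\times H\times B\times S^k$.
Define
\[\cT_s=\big\{G<2,\ b=\iota\big((1-s)\lambda+s\mu\big)\big\},\qquad
\cY_s=\cT_s\cap\{G\leqslant1\}.\]
Near a point of $\cT_s$, the vectors $e_g$ with $g\in J(x)$ are
orthonormal.

\begin{lemma}\label{decrease}
At a point of $\cT_s$, let $\lambda_g>0$, and move $v$ alone in the
direction $e_g-v_gv$. If $G_1+G_2>0$, then the derivative of $G_1+G_2$ is
negative.
\end{lemma}

\begin{proof}
The functions $1-U(x)$ and $1-u_m$ have the form
$p=\sum_hw_h\omega(v_h)$. The derivative of $p$ is
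\[w_g\omega'(v_g)-v_g\sum_hw_hv_h\omega'(v_h)
=w_g\omega'(v_g)-v_g\big(2p+o(1)\big).\]
If $1/2\leqslant p\leqslant1-a$ and $w_g\geqslant1-a/2$, this is positive
whatever the sign of $v_g$. These inequalities hold for $1-U(x)$ when
$G_2>0$. When $G_1>0$, Lemma \ref{convex} shows that they hold for every
$m$ with $u_m<a_1$, and there is at least one such $m$. Finally, each of
$G_1,G_2$ has zero differential where it vanishes.
\end{proof}

\begin{lemma}\label{regular}
The fibres of $\cT_s$ are manifolds on which $1$ is a regular value of
$G$. The families $\cY_0$ and $\cY_1$ are isomorphic.
\end{lemma}

\begin{proof}
Fix a point of $\cT_s$ and a vector $\dot b\in T_bB$. By orthonormality,
there is a skew-symmetric matrix $\Omega$ with $\Omega e_g=de_g(\dot b)$
for all $g\in J(x)$. The vector $(\dot b,\Omega v)$ annihilates the
corresponding $dv_g$, hence also $dG$, $d\lambda$ and $d\mu$. It follows
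that the equation defining $\cT_s$ is a submersion. It also follows that
any vector can be corrected to one tangent to $\cT_s$ without changing the
value of $dG$ on it.

So it suffices to check that $dG\neq0$ in the ambient manifold when $G=1$.
If $G_1+G_2>0$ this is Lemma \ref{decrease}. Otherwise $G_0=1$ and
$dG=dG_0\neq0$.

The action on $\bigcup\{s\}\times\cY_s$ is proper and cocompact, because
this set maps properly to $\{G_0\leqslant1\}$. Lemma \ref{ehresmann}
applies.
\end{proof}

\begin{lemma}\label{Y1}
The family $\cY_1$ is trivial.
\end{lemma}

\begin{proof}
Let $\Sigma=\{(b,v):G_1<2,\ b=\iota(\mu)\}$. This set does not depend on
$y$. By \eqref{centre}, each of its points gives a point $(y,x_0,b,v)$ of
$\cT_1$. So $\Sigma$ is a manifold, by the previous proof, and $\cT_1$ is
open in $Z\times H\times\Sigma$.

For $s\in[0,1]$, the value $1$ is regular for $G+s\,d_H(x,x_0)^2$. Indeed,
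move $x$ towards $x_0$. This leaves $G_1$ unchanged. By Lemmas \ref{G0}
and \ref{convex}, each of $G_0$, $G_2$ and $s\,d_H(x,x_0)^2$ has negative
derivative if it is positive. If all three vanish, Lemma \ref{regular}
applies.

By Lemma \ref{ehresmann} and \eqref{centre}, $\cY_1$ is isomorphic to
$\{G_1+d_H(x,x_0)^2\leqslant1\}$. Apply to $x$ the unique composition of a
dilation and a horizontal translation that sends $x_0$ to $(0,1)$. The
resulting point $x'$ is a $\Gamma$-invariant function, since every
$A_y(g)$ is such a composition. Our family becomes $Z\times V$, with
\[V=\big\{(x',b,v)\in H\times\Sigma:
G_1+d_H\big(x',(0,1)\big)^2\leqslant1\big\}.\qedhere\]
\end{proof}

\begin{lemma}\label{Y0}
The family $\cY_0$ is isomorphic to $\cD$.
\end{lemma}

\begin{proof}
On $\cT_0$ the point $b$ is a function of $(y,x)$, so we regard $\cT_0$ as
an open subset of $Z\times H\times S^k$. Let $v_*$ be the unit vector
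proportional to $\sum\lambda_ge_g$, and put
$G'=\frac4a(1-\langle v,v_*\rangle)$.

For $s\in[0,1]$, the value $1$ is regular for $G+sG'$. Note first that
$v\neq-v_*$ on $\cT_0$, since otherwise $U(x)=1-o(1)$. Move $v$ in the
direction $v_*-\langle v,v_*\rangle v$. This is a positive combination of
the directions in Lemma \ref{decrease}. So each of $G_1+G_2$ and $sG'$ has
negative derivative if it is positive. If both vanish, Lemma \ref{regular}
applies.

If $G'\leqslant1$, the Cauchy--Schwarz inequality shows that the support
of $\lambda$ carries mass at least $1-a/2$, and then $G_1=G_2=0$. By Lemma
\ref{ehresmann}, $\cY_0$ is therefore isomorphic to
$\{G_0+G'\leqslant1\}$.

The vector $v_*$ is orthogonal to the last basis vector of $\R^{k+1}$.
Apply to $v$ the reflection that exchanges these two vectors, and write the
result as $(v',t)\in\R^k\times\R$. The coordinate $q=2v'/\sqrt{a(1+t)}$ is
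$\Gamma$-invariant and satisfies $|q|^2=G'$.
\end{proof}

Proposition \ref{trivial} follows from Lemmas \ref{disc}, \ref{regular},
\ref{Y1} and \ref{Y0}.

\section{Proof of Theorem \ref{existence}}\label{proofA}

Fix $r$, and from now on let $\eps=1/(4r)$. We first lower the exponents
without repeating the costly construction of Section \ref{one}.

\begin{lemma}
There is a model of dimension $N$, with $6\leqslant N\leqslant Cr$, whose
exponents all equal $\eps$ and whose family $\cW$ is trivial.
\end{lemma}

\begin{proof}
Lemma \ref{separate} gives $n'\leqslant12Qr+1$ functions $\psi_i'$ for the
exponent $\eps$. Start from the model of Proposition \ref{trivial} with
$k=n'+k_0$, where $k_0$ is a large constant independent of $r$. Deform it
in four steps:
\begin{enumerate}
\item change to $\eps$ the exponents of $n'$ of the $k$ zero coordinates;
\item move the functions in these coordinates linearly from $0$ to
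$\psi_i'$;
\item move the original functions $\psi_i$ linearly to $0$;
\item change all remaining exponents to $\eps$.
\end{enumerate}
Every stage is a model. Exponents vary only where the function is zero, so
the action depends smoothly on the parameter. The proof of Lemma
\ref{proper} is uniform along each step. By Lemma \ref{ehresmann}, all the
families $\cW$ are isomorphic.
\end{proof}

For this model the maps $A_y(g)$ are similarities. We have a manifold with
boundary $V$, on which $\Gamma$ acts smoothly, properly and cocompactly.
We also have diffeomorphisms $\Phi_y\colon V\to\R^N_+\setminus\Lambda_y$,
continuous in $y$ together with all their derivatives, such that
\begin{equation}\label{equivariant}
\Phi_y(gv)=A_y(g)\,\Phi_{g^{-1}y}(v).
\end{equation}
Fix a compact set $K\subset V$ whose translates cover $V$.

\begin{lemma}\label{approx}
We may assume that each derivative of $\Phi_y$ is $\frac14$-H\"older in
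$y$, uniformly on $K$.
\end{lemma}

\begin{proof}
Let $\Psi_y=\sum_i\chi_i(y)\Phi_{y_i}$, where $(\chi_i)$ is now a fine
Lipschitz partition of unity on $Z$ and $y_i$ lies in the support of
$\chi_i$. Take a smooth compactly supported $\vartheta\geqslant0$ on $V$
whose translates sum to $1$, and set
\[\Phi'_y(v)=\sum_g\vartheta(g^{-1}v)\,A_y(g)\Psi_{g^{-1}y}(g^{-1}v).\]
This map satisfies \eqref{equivariant} and has the required regularity. Its
last coordinate vanishes exactly on $\partial V$.

If the partition is fine enough, $\Phi'$ is $C^1$ close to $\Phi$ on
$Z\times K$. By equivariance, each $\Phi'_y$ is then a local diffeomorphism
to $\R^N_+\setminus\Lambda_y$. It is proper, because $\Gamma$ acts
cocompactly on $Z\times V$ and properly on $\cW$. So it is a covering. Its
source is connected and its target is contractible, hence it is a
diffeomorphism.
\end{proof}

Let $\overline V=V\cup Z$ be the Gromov compactification, in which $g_jK$
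converges to $\xi$ exactly when $g_j$ does. The action on $\overline V$
satisfies (i) and (ii) of Definition \ref{def}. Extend $\Phi_y$ by $f_y$
on $Z\setminus\{y\}$, and put $\Phi_y(y)=\infty$.

\begin{lemma}
The map $\Phi_y$ is a homeomorphism from $\overline V$ to
$\R^N_+\cup\{\infty\}$.
\end{lemma}

\begin{proof}
It is bijective, and continuous on $V$ and on $Z$. Given $g$, choose $\eta$
with $g$ near $(\eta,y)$. By \eqref{shadow} and \eqref{equivariant}, the
set $\Phi_y(gK)$ lies within $Ce^{\eps\beta_y(g)}$ of $f_y(\eta)$, and at
distance at least $C^{-1}e^{\eps\beta_y(g)}$ from $\Lambda_y$.

If $g\to\xi\neq y$, then $\beta_y(g)\to-\infty$ and $\eta\to\xi$, so
$\Phi_y(gK)\to f_y(\xi)$. If $g\to y$, then
$\max\{(\eta|y),\beta_y(g)\}\to\infty$ by \eqref{tree}, so
$\Phi_y(gK)\to\infty$.
\end{proof}

\begin{lemma}
The charts $\Phi_y\colon\overline V\setminus\{y\}\to\R^N_+$ form an
invariant $C^r$ atlas.
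\end{lemma}

\begin{proof}
Let $T=\Phi_{y'}\circ\Phi_y^{-1}$. It is smooth away from $\Lambda_y$.
Consider $g$ close to a point $\xi\in Z\setminus\{y,y'\}$. Then
$\beta_y(g)$ and $\beta_{y'}(g)$ both equal $-|g|+O(1)$, and
\eqref{conformal} gives $\delta(g^{-1}y,g^{-1}y')=O(e^{-|g|})$. On
$\Phi_y(gK)$ we have
\[T=A_{y'}(g)\circ\big(\Phi_{g^{-1}y'}\circ\Phi_{g^{-1}y}^{-1}\big)
\circ A_y(g)^{-1}.\]
By Lemma \ref{approx}, the middle factor is within $O(e^{-|g|/4})$ of the
identity in the $C^r$ sense. Therefore
\begin{align*}
DT&=e^{2\eps((g|y')-(g|y))}\,\mathrm{Id}+O(e^{-|g|/4}),\\
D^jT&=O\big(e^{((j-1)\eps-1/4)|g|}\big)\qquad(2\leqslant j\leqslant r).
\end{align*}
Since $(r-1)\eps<1/4$, the higher derivatives tend to $0$ as $g\to\xi$. The
first derivative converges because the Gromov product is continuous.

All derivatives up to order $r$ thus extend continuously to the points of
$\Lambda_y$ in the domain of $T$. These points lie in the boundary of the
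half-space, so $T$ is $C^r$. By \eqref{equivariant}, every element of
$\Gamma$ is a similarity in suitable charts.
\end{proof}

The $C^r$ manifold $\overline V$ is homeomorphic to $D^N$ and
$N\geqslant6$. By the $h$-cobordism theorem \cite{Sm}, it is diffeomorphic
to $D^N$.

It remains to bound the distortion. Give $V$ an invariant Riemannian
metric. By \eqref{equivariant} and the compactness of $Z\times K$, the maps
$\Phi_y$ have bounded distortion from this metric to the Euclidean one. The
ball is covered by two compact sets, each contained in a chart. So the
invariant metric has bounded distortion with respect to the standard metric
of $D^N$. This bounds the distortion of all elements of $\Gamma$ on $V$,
and on $\overline V$ by continuity. The proof of Theorem \ref{existence} is
complete.

\section{Proof of Theorem \ref{rigidity}}\label{proofB}

By a theorem of Sullivan and Tukia (see \cite{Tu}), a uniformly
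quasiconformal group on $S^2$ is conjugate to a M\"obius group. Applied to
the double of the disc, this settles the case $N=2$. We therefore work on
the sphere $S=\partial D^N$, of dimension $m=N-1\geqslant2$, with
$r\geqslant m+3$.

The group $\Gamma$ is a free product of a free group and finitely many
one-ended quasiconvex subgroups. If these are virtually Kleinian, then so
is $\Gamma$, by Kurosh's theorem and Klein's combination theorem. Condition
(ii) of Definition \ref{def} passes to quasiconvex subgroups, and we shall
not use condition (i). So we assume that $\Gamma$ is one-ended. Then $Z$ is
connected, locally connected and has no cut point \cite{BM,Sw}.

We begin by zooming in on a point of $Z$.

\begin{lemma}\label{zoom}
Let $g_j=s_1\cdots s_j$ be a word geodesic ray converging to $x\in Z$, and
fix a chart of $S$ centred at $x$. Along a subsequence, $g_j^{-1}$ tends to
a point $y$, and there are scalars $\lambda_j\to0$ such that
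$\lambda_j^{-1}g_j$ converges locally in $C^{r-1}$ to a quasiconformal
diffeomorphism $\Phi\colon S\setminus\{y\}\to\R^m$.
\end{lemma}

\begin{proof}
Put $x_j=g_j^{-1}x$ and $g_{ij}=s_{i+1}\cdots s_j$. Let $B_j$ be the
spherical ball of centre $x_j$ and of small fixed radius. The Gromov
products $(x_j|g_{ij}^{-1})$ are bounded. By (ii), the diameter of
$g_{ij}(2B_j)$ therefore tends to $0$ uniformly as $j-i\to\infty$.

It follows that the maps $g_{ij}$ are uniformly quasisymmetric on $B_j$
\cite[Chapter 11]{He}. For a fixed large $\ell$, the diameter of
$g_{i,j+\ell}(B_{j+\ell})$ is then at most half that of $g_{ij}(B_j)$. So
these diameters decay exponentially in $j-i$.

The logarithms of the Jacobians of the generators are Lipschitz. Hence the
Jacobian of $g_{ij}$ varies by a bounded factor on $B_j$. Put
$\lambda_j=|\det Dg_j(x_j)|^{1/m}$. By quasiconformality, all singular
values of $Dg_{ij}$ on $B_j$ are comparable to $\lambda_j/\lambda_i$.
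Comparing volumes shows that this ratio decays exponentially in $j-i$.

After shrinking the balls, we can use normal coordinates at the points
$x_i$. Let $h_i=Dg_{ij}(x_j)^{-1}\circ g_{ij}$ on $B_j$. Then $h_j$ is the
identity and $h_{i-1}=E_i\circ h_i$, where $E_i$ is the conjugate of
$Ds_i(x_i)^{-1}\circ s_i$ by $Dg_{ij}(x_j)$. On the bounded set
$h_i(B_j)$, the map $E_i$ is within $O(\lambda_j/\lambda_i)$ of the
identity in $C^r$. These errors are summable. So $\lambda_j^{-1}g_j$ is
bounded in $C^r$ on $B_j$, and the inverse of its differential is bounded
too.

Pass to a subsequence along which $x_j$ converges and, for each $\ell$, the
element $\gamma_\ell=g_{j-\ell,j}$ is eventually constant. Then $g_j^{-1}$
and $\gamma_\ell^{-1}$ tend to a point $y\neq\lim x_j$. By (ii), any compact
subset of $S\setminus\{y\}$ is mapped into $B_{j-\ell}$ by some
$\gamma_\ell$, for all large $j$. The bounds thus hold on every compact
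set, and a further subsequence converges.

The limit is a local diffeomorphism and a limit of injective maps, so it is
a quasiconformal embedding. A point is removable for such maps, hence the
image is all of $\R^m$.
\end{proof}

Let $p$ be the least dimension of a $C^1$ submanifold of $S$ that contains
a nonempty open subset of $Z$.

\begin{lemma}\label{chart}
There are $y\in Z$ and a quasiconformal $C^{r-1}$ diffeomorphism
$\Phi\colon S\setminus\{y\}\to\R^m$ with two properties. The set
$\Lambda=\Phi(Z\setminus\{y\})$ lies in $\R^p$. For every $g\in\Gamma$, the
differential of $\Phi g\Phi^{-1}$ is conformal at each point of $\Lambda$
where it is defined.
\end{lemma}

\begin{proof}
At each point of $Z$, the pullbacks of the round conformal structure by the
elements of $\Gamma$ form a bounded subset of
$\mathrm{SL}_m(\R)/\mathrm{SO}(m)$. Its circumcentre defines an invariant
Borel conformal structure $c$ on $TS|_Z$, as in \cite{Tu}.

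Let $\nu$ be the Hausdorff measure of $(Z,\delta)$. Choose a point $x$ at
which $c$ is approximately continuous for $\nu$, in an open subset of $Z$
contained in a $p$-dimensional $C^1$ submanifold. Apply Lemma \ref{zoom} at
$x$. Then $\Lambda$ lies in the tangent space of this submanifold.

On compact subsets of $Z\setminus\{y\}$, the map $g_j$ multiplies $\delta$
by a factor comparable to $e^{-|g_j|}$, by \eqref{conformal}. Hence
$c\circ g_j$ tends to $c(x)$ in measure there. By invariance,
$c=\Phi^*(c(x))$ almost everywhere. After a linear change of coordinates,
$c(x)$ is Euclidean and $\Lambda\subset\R^p$. The second property now holds
almost everywhere, and everywhere by continuity.
\end{proof}

Put $\Phi(y)=\infty$.

\begin{lemma}\label{mobius}
If $p\geqslant3$, then $\Gamma$ acts on $\Phi(Z)$ by restrictions of
M\"obius transformations of $\R^p\cup\{\infty\}$.
\end{lemma}

\begin{proof}
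By the minimality of $p$, no nonempty open subset of $\Lambda$ lies in a
$C^1$ hypersurface of $\R^p$. This has two consequences. First, a M\"obius
map is determined by its restriction to such a subset. Second, if a $C^1$
function on $\R^p$ vanishes on such a subset, then so does its
differential.

Fix $g$, and let $T$ be the restriction of $\Phi g\Phi^{-1}$ to $\R^p$,
followed by the orthogonal projection to $\R^p$. The discarded component
vanishes on $\Lambda$, hence so does its differential. Thus $DT$ is
conformal on $\Lambda$. In other words, the traceless part of
$DT^{\mathsf t}DT$ vanishes on $\Lambda$. Its first and second derivatives
then vanish there too.

Since $p\geqslant3$, it follows that $T$ has the $3$-jet of a M\"obius map
at each point of $\Lambda$. Indeed, the first prolongation of the conformal
Lie algebra is realized by M\"obius maps, and the second prolongation is
zero \cite[Chapter I]{Ko}.

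Retract a neighbourhood of the manifold of $2$-jets of M\"obius maps
smoothly onto it. This assigns to each $z$ near $\Lambda$, in the domain of
$T$, a M\"obius map $M(z)$. The map $M$ is $C^{r-3}$. For $z\in\Lambda$,
$M(z)$ has the same $2$-jet as $T$ at $z$, and the statement on $3$-jets
gives $dM(z)=0$.

By Morse's theorem \cite{Mo}, the critical values of a $C^p$ function on an
open subset of $\R^p$ form a null set. As $r-3\geqslant p$, the matrix
entries of $M$ are constant on connected subsets of $\Lambda$.

Write $\Phi_g=\Phi\circ g$ and $y_g=g^{-1}y$. We have shown that $\Phi_g$
and $\Phi_{g'}$ differ by a M\"obius map on each component of
$Z\setminus\{y_g,y_{g'}\}$. It remains to compare the components.

Let $O$ be a small connected open neighbourhood of $y$ in $Z$, and let
$y_g\notin\overline O$. On each component $O_i$ of $O\setminus\{y\}$, write
$\Phi_g=M_i\Phi$. Since $Z$ has no cut point, every component of
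$Z\setminus\{y,y_g\}$ accumulates at both $y$ and $y_g$. Hence every $M_i$
sends $\Phi(y_g)$ to $\infty$.

Changing $g$ multiplies all the $M_i$ on the left by one M\"obius map,
because $O$ is connected. So $M_j^{-1}M_i$ does not depend on $g$. It fixes
a dense subset of $\Phi(Z\setminus\overline O)$, and is therefore the
identity. Consequently $\Phi_g=M_i\Phi$ on all of $Z$. As $O$ is
arbitrarily small, this applies to every $g$ that moves $y$, and these
elements generate $\Gamma$.
\end{proof}

If $p\geqslant3$, we obtain a representation of $\Gamma$ in the M\"obius
group. It acts properly and cocompactly on the distinct triples of
$\Phi(Z)$. It is therefore faithful, discrete and convex cocompact.

Suppose finally that $p\leqslant2$, so that $\Phi(Z)\subset S^2$.
Quasiconformal homeomorphisms of spheres are quasi-M\"obius, so $\Gamma$
acts on $\Phi(Z)$ by uniformly quasi-M\"obius maps. If $\Phi(Z)=S^2$, we
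conclude by the Sullivan--Tukia theorem.

Otherwise we use cocompactness on triples twice. Normalizing three points
of a quadruple shows that $\Phi$ is quasi-M\"obius on $(Z,\delta)$, hence
quasisymmetric. Moreover $\Phi(Z)$ is porous. If it were not, expanding
balls in which it is almost dense would give, in the limit, an embedding of
a plane in $Z$. By minimality of the action, $Z$ would then be a closed
surface, and $\Phi(Z)$ would be $S^2$.

A porous subset of $S^2$ has Assouad dimension less than $2$. So the Ahlfors
regular conformal dimension of $Z$ is less than $2$
\cite[Theorem 14.16]{He}. Ha\"{\i}ssinsky \cite{Ha} proved that a
hyperbolic group whose boundary is planar, is not the sphere and has Ahlfors
regular conformal dimension less than $2$ is virtually Kleinian. This ends
the proof of Theorem \ref{rigidity}.

The argument gives more when $Z$ is connected and not planar. In that case
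no passage to a finite index subgroup is needed, and the action on the limit
set is itself conjugate, by the chart $\Phi$, to a M\"obius action.

\end{document}
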